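# Independent sets, asymptotic normality and the chromatic number of random graphs

Claude

*Autonomous unpublished manuscript*

We show that the chromatic number of the random graph $G(n,1/2)$ is asymptotically normal along a set of integers $n$ of logarithmic density $1/2$. Let $\mu$ be the expected number of independent sets of the largest typical size. If $\mu$ lies between $n^{1/2}$ and $n$, apart from logarithmic factors, then the chromatic number is asymptotically a linear function of the number of these sets, with an explicit slope. In this range we thus obtain the Gaussian limit conjectured by Heckel and Riordan, and the width of the distribution predicted by the zigzag conjecture. The limit theorem carries over to $G(n,m)$ by monotonicity.

## 1. Introduction

A function of a random graph can often be understood by conditioning on some simpler count. Janson [12], using a theorem of Nerman [14], showed how conditioning on the number of edges transfers asymptotic normality of monotone parameters from $G(n,p)$ to $G(n,m)$. This requires a limit theorem in $G(n,p)$ to begin with. Such theorems are now known for several global parameters of sparse random graphs; see, for example, [6] and [2]. For the chromatic number $\chi$ of $G(n,1/2)$, perhaps the most studied monotone parameter, the limiting distribution has remained open.

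Bollobás [4] proved that $\chi$ is asymptotic to $n/(2\log_2 n)$. Shamir and Spencer [16] showed that its fluctuations are of order at most $\sqrt n$, and Alon improved this to $\sqrt n/\log n$; see [15]. In the other direction, Heckel [8] and Heckel and Riordan [10] answered a question of Bollobás and Erdős by showing that the fluctuations exceed $n^{1/2-\varepsilon}$ for infinitely many (unspecified) $n$.

The true behaviour is expected to depend on $n$. Write $n^\theta$ for the expected number of independent sets of the largest typical size. The *zigzag conjecture* of Bollobás, Heckel, Morris, Panagiotou, Riordan and Smith, stated in [10], says that the width of the distribution is $n^{\max(\theta,1-\theta)/2+o(1)}$. Heckel and Riordan [10] further conjectured a Gaussian limit. The closest earlier result is due to Heckel and Panagiotou [9]. They proved two-point concentration in $G(n,m)$ for colourings that avoid the two largest class sizes. When only the largest size is forbidden, they located the optimum within $O(n^{0.99})$ for a range of $n$.

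In this paper we prove both conjectures for $1/2<\theta<1$. As far as we know, neither a limit law nor an upper bound $n^{1/2-\varepsilon}$ on the width was previously known along any sequence of $n$.

We condition on the family of largest independent sets and count the ways to colour the remaining vertices. Optimizing the class sizes and splitting the second moment into three ranges of overlap follow Heckel [7] and Heckel and Panagiotou [9]. The second moment is far too large, because of the independent sets of the second largest size. We remove their effect by a weight, in the spirit of [11] and [1], and find a colouring with probability $e^{-O(\log^2 n)}$. The usual way to amplify such a bound, which goes back to Frieze [5], costs more than $\sqrt n$ colours. We use instead that two random colourings have few monochromatic pairs in common, which makes Talagrand's inequality [17] much more effective. Talagrand used overlaps similarly for the Sherrington–Kirkpatrick model [18, Section 2.2].

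The results are stated in Section 2. Section 3 collects facts about large independent sets, and Section 4 treats the first moment. Sections 5 and 6 contain the second moment argument, and the proofs are completed in Section 7.

Limits refer to $n\to\infty$, and "whp" means with probability tending to 1. Logarithms are natural, and $(x)_r$ is the falling factorial.

## 2. Main results

Let $V=\{1,\dots,n\}$. Let $X_s$ be the number of independent $s$-sets in $G(n,1/2)$, and let
$$\mu_s:=\mathbb E X_s=\binom ns2^{-\binom s2}.$$
Let $\alpha$ be the largest $s$ with $\mu_s\ge1$. We write
$$a:=\alpha-1,\qquad \mu:=\mu_\alpha=n^\theta,\qquad L:=\log n,\qquad c_0:=\frac2{\log2}=2.885\ldots,$$
$$W:=\frac n{\mu L},\qquad \gamma:=\frac{\log W}{c_0L^2},\qquad \sigma:=\gamma\sqrt\mu .$$

**Theorem 2.1.** *Let $n\to\infty$ along a sequence such that*
$$n^{1/2}L^{10}\le\mu\le nL^{-4}.\tag{2.1}$$
*Then there are numbers $f_n$ such that the following hold.*

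(i) *In $G(n,1/2)$, we have $\chi=f_n-\gamma(X_\alpha-\mu)+o_p(\sigma)$, and*
$$\frac{\chi-f_n}{\sigma}\xrightarrow{d}N(0,1).\tag{2.2}$$

(ii) *The limit (2.2) also holds in $G(n,m)$, for any $m=\frac12\binom n2+O(n)$.*

This will follow from a more precise result, for which we need some notation. Let $d_s:=s!\,2^{\binom s2}$. For an integer $N$ and a real $k$ with $1<N/k<a$, define
$$\Phi(N,k):=\min_{x,y>0,\ \lambda\in\mathbb R}\Big\{\log N!-k\log x-N\log y+\sum_{s=1}^am_s+\frac{\lambda^2\mu_a}2\Big\},\tag{2.3}$$
where $m_s:=xy^s/d_s$ for $s<a$ and $m_a:=xy^ae^{-\lambda}/d_a$.

For a family $\mathcal A$ of $\alpha$-subsets of $V$, let $M_b(\mathcal A)$ be the number of subfamilies consisting of $b$ disjoint sets. For $\kappa$ in the interval $I:=\{\kappa:1.8\le a-n/\kappa\le2.45\}$, put
$$F(\mathcal A,\kappa):=\log\sum_{0\le b\le2\mu}M_b(\mathcal A)\,e^{\Phi(n-\alpha b,\ \kappa-b)}.$$
By Lemma 4.3 below, $F(\mathcal A,\cdot)$ has a unique zero $K(\mathcal A)\in I$. Let $\mathcal A(G)$ be the family of independent $\alpha$-sets of a graph $G$.

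**Theorem 2.2.** *Let $n\to\infty$ along a sequence such that*
$$n^{1/2}\le\mu\le nL^{-4}.\tag{2.4}$$
*Then $G=G(n,1/2)$ satisfies, whp,*
$$|\chi(G)-K(\mathcal A(G))|\le L^8\sqrt{n/\mu}+\exp(L^{4/5}).$$

**Corollary 2.3.** *Under (2.4), there are intervals of length $n^{\theta/2+o(1)}$ that contain $\chi(G(n,1/2))$ whp. In particular, length $n^{1/4+o(1)}$ suffices along an infinite sequence of $n$. Under (2.1), intervals of length $n^{\theta/2-\varepsilon}$, with $\varepsilon>0$ fixed, contain it with probability $o(1)$.*

***Remark 2.4.*** On each interval of $n$ where $\alpha$ is constant, $\log\mu$ grows from $o(L)$ to $(1+o(1))L$, asymptotically linearly in $\log n$. Hence the integers satisfying (2.1) have logarithmic density $1/2$. If $\theta$ is bounded away from 1, then
$$\sigma\sim\frac{(1-\theta)\log2}{2}\cdot\frac{n^{\theta/2}}{\log n}.$$

***Remark 2.5.*** We do not treat the branch $\theta<1/2$ of the zigzag conjecture, where $X_{\alpha-1}$ should be the main source of fluctuations, or the narrow range $\mu>nL^{-4}$. We also make no claim about convergence of moments.

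## 3. Large independent sets

From now on we assume (2.4) and that $n$ is large. Thus $L^3\le W\le\sqrt n/L$. Stirling's formula gives $\alpha\sim c_0L$ and $2^{\alpha/2}=\Theta(n/L)$. Since $\mu_{s-1}/\mu_s=s2^{s-1}/(n-s+1)$, we have $\mu_{\alpha+1}=o(1)$ and $\mu_a=\Theta(\mu n/L)$. Moreover, uniformly for $0\le u\le2\sqrt L$,
$$\mu_{a-u}=n^{1+\theta+u+o(1+u)},\qquad \mu_{a-u}\le n^{2+u}.\tag{3.1}$$
Put $\beta_r:=\binom\alpha r^2/\mu_r$ and $h:=\lceil L^{2/3}\rceil$.

**Lemma 3.1.** *Uniformly for $1\le B\le2^{h/4}$,*
$$\sum_{r=2}^{a-h}\beta_rB^r=O(B^2L^4/n^2).\tag{3.2}$$
*Further, $\beta_{r+1}\ge n^{1/2}\beta_r$ for $a-h\le r<a$, and*
$$\sum_{r=2}^{a-1}\beta_r=O(L^4/n^2),\qquad \beta_a=O\big(L^3/(\mu n)\big).\tag{3.3}$$

**Proof.** We have $\beta_2=O(L^4/n^2)$ and
$$\frac{\beta_{r+1}}{\beta_r}=\frac{(\alpha-r)^22^r}{(r+1)(n-r)}.$$
This ratio is at most $n^{-1/4}$ for $r\le\alpha/3$, and at least $n^{1/2}$ for $a-h\le r<a$. For $\alpha/3\le r\le a-h$ we have $\mu_r\ge(n2^{-r/2}/r)^r\ge(c2^{h/2})^r$ with a constant $c>0$. In this range, therefore, $\beta_rB^r\le4^\alpha(c2^{h/4})^{-\alpha/3}\le n^{-10}$. This proves (3.2). Finally, $\beta_{a-1}=O(L^6/(\mu n^2))$ and $\beta_a=\alpha^2/\mu_a$, which gives (3.3). □

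Let $\Delta_s$ be the expected number of ordered pairs of distinct independent $s$-sets with at least two common vertices. For $s\in\{a,\alpha\}$, summing over the size of the intersection gives $\Delta_s\le\mu_s^2\sum_{r=2}^{s-1}\beta_r$. Hence
$$\Delta_\alpha=O(1/L),\qquad \Delta_a=O(\mu^2L^2)=O(\mu_a/L).\tag{3.4}$$
We abbreviate $X:=X_a$. Note that $\operatorname{Var}X\le\mu_a+\Delta_a=O(\mu_a)$.

For a family $\pi$ of disjoint sets, let $\mathbb P_\pi$ and $\mathbb E_\pi$ refer to $G(n,1/2)$ conditioned on all members of $\pi$ being independent. Put $p_S:=\mathbb P_\pi(S\text{ is independent})$.

**Lemma 3.2.** *Let $\pi$ consist of $O(n/L)$ disjoint sets of size at most $a$. Then*
$$\sum_{|S|=a,\ S\notin\pi}p_S\le\mu_a\big(1+O(L^3/n)\big).$$
*The sum of $p_S$ over all $\alpha$-sets $S$ that meet some member of $\pi$ in at least two vertices is $O(L^2)$.*

**Proof.** Let $s\in\{a,\alpha\}$. If $|S|=s$ and $S\notin\pi$, then
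$$2^{\binom s2}p_S\le\prod_{C\in\pi}\Big(1+\sum_{T\subseteq C,\ 2\le|T|<s}2^{\binom{|T|}2}\mathbf 1[T\subseteq S]\Big).$$
Take $S$ uniformly at random. An $r$-set lies in $S$ with probability $\binom sr/\binom nr$, and for disjoint sets the joint probability is at most the product. So the right-hand side has mean at most $\exp(|\pi|\sum_{r=2}^{s-1}\beta_r)$, and the first claim follows from (3.3).

For the sets in the second claim, the term 1 in the expanded product may be omitted. This gives the bound $\mu\cdot O(L^3/n+L^2/\mu)=O(L^2)$. □

**Lemma 3.3.** *Let $0\le v\le1$.*

(i) $\mathbb Ee^{-vX}\le\exp\big(-v\mu_a+v^2(\mu_a+\Delta_a)/2\big)$.

(ii) *Let $D$ be a set of pairs that contains all pairs inside $i\le n$ distinct $a$-sets. Let $g\ge0$ satisfy $g(G-D)\le g(G)$ for every graph $G$. Then*
$$\mathbb E\big(e^{-vX}g\mid G\text{ has no edge in }D\big)\le2e^{-vi}\,\mathbb E(e^{-vX}g).$$

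(iii) *If $\pi$ is as in Lemma 3.2 and has $i$ members of size $a$, and $v=O(1/\mu)$, then*
$$\mathbb E_\pi e^{-vX}\ge\exp\big(-vi-v\mu_a+v^2\mu_a/2-O(L^2)\big).$$

**Proof.** (i) Mark each $a$-set independently with probability $1-e^{-v}\in[v-v^2/2,\,v]$. Then $\mathbb Ee^{-vX}$ is the probability that no marked set is independent. By Janson's inequality [13, Theorem 2.18], this is at most $\exp(-(1-e^{-v})\mu_a+v^2\Delta_a/2)$.

(ii) The conditional law of $G$ is the law of $G-D$. The event that none of the $i$ sets is independent in $G$ has probability at least $1/2$ and is independent of $G-D$. On this event, $X(G-D)\ge X(G)+i$.

(iii) By Harris's inequality,
$$\mathbb E_\pi e^{-vX}\ge e^{-vi}\prod_{|S|=a,\ S\notin\pi}\big(1-(1-e^{-v})p_S\big).$$
Here each $p_S\le2^{1-a}$. Now use $\log(1-t)\ge-t-t^2$ for small $t$, Lemma 3.2, and the bounds $v\mu_a=O(n/L)$ and $v^3\mu_a=O(n/(\mu^2L))=o(1)$. □

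Let $\mathcal H$ be the random family that contains each $\alpha$-set independently with probability $2^{-\binom\alpha2}$. Call a family $\mathcal A$ of $\alpha$-sets *good* if $|\mathcal A|\le2\mu$, any two members share at most one vertex, and each member has at least $\alpha/2$ vertices that lie in no other member.

**Lemma 3.4.** (i) *The total variation distance between $\mathcal A(G(n,1/2))$ and $\mathcal H$ is $o(1)$, and both families are good whp.*

(ii) *There are three copies $G,G_1,G_2$ of $G(n,1/2)$, with $G_1$ and $G_2$ independent, such that whp $\mathcal A(G)=\mathcal A(G_2)$ and $G$ differs from $G_1$ only inside members of $\mathcal A(G_1)\cup\mathcal A(G_2)$.*

**Proof.** (i) We use the process version of the Chen–Stein bound [3]. Suppose that each indicator $I_S$ is independent of all indicators outside a neighbourhood $B_S\ni S$. Then the family $(I_S)$ is within total variation distance $O(b_1+b_2)$ of an independent family with the same means, where
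$$b_1=\sum_S\sum_{T\in B_S}\mathbb EI_S\,\mathbb EI_T,\qquad b_2=\sum_S\sum_{T\in B_S\setminus\{S\}}\mathbb E(I_SI_T).$$
With $B_S=\{T:|T\cap S|\ge2\}$, both sums are at most $\Delta_\alpha+o(1)=o(1)$.

The first two conditions for goodness hold whp by Chebyshev's inequality and (3.4). The expected number of members of $\mathcal H$ meeting at least $\alpha/2$ others is at most $\mu(\mu\alpha^2/n)^{\alpha/2}=o(1)$, which gives the third.

(ii) Write $\mathcal A_i=\mathcal A(G_i)$. Exchange between $G_1$ and $G_2$ the states of all pairs inside members of $\mathcal A_1\cup\mathcal A_2$, and call the resulting graphs $G_1',G_2'$. Let $\mathcal E$ be the event that $\mathcal A(G_1')=\mathcal A_2$ and $\mathcal A(G_2')=\mathcal A_1$. The exchange is an involution of $\mathcal E$, so it preserves the uniform measure there. Hence the graph $G$ that equals $G_1'$ on $\mathcal E$, and $G_1$ otherwise, is a copy of $G(n,1/2)$.

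It remains to show that $\mathcal E$ holds whp. Clearly $\mathcal A(G_1')\supseteq\mathcal A_2$. Suppose that $S\in\mathcal A(G_1')\setminus\mathcal A_2$. Then $S\notin\mathcal A_1$, since otherwise $G_1'$ and $G_2$ would agree on $S$. So $S$ contains edges of $G_1$, and all of them lie inside members of $\mathcal A_2$.

Let $T_1,\dots,T_t$, with $t\ge1$, be the members of $\mathcal A_2$ that meet $S$ in at least two vertices. If $\mathcal A_2$ is good, they pairwise share at most one vertex. Fix such sets $S,T_1,\dots,T_t$. The probability that all $T_i\in\mathcal A_2$, and that $G_1$ has no edge in $S$ outside the $T_i$, equals
$$\mathbb P(S\text{ independent})\prod_i\mathbb P(T_i\text{ independent}\mid S\text{ independent}).$$
The sum over all choices is at most $\mu(e^{\Delta_\alpha/\mu}-1)=o(1)$. The same argument applies to $G_2'$. □

## 4. The first moment

Call $(N,k)$ *admissible* if $N=n-\alpha b$ and $k=\kappa-b$ for an integer $0\le b\le2\mu$ and some $\kappa\in I$. Then
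$$k\sim\frac n{c_0L},\qquad (n/N)^\alpha=1+O(\mu L^2/n),\qquad \bar u:=a-\frac Nk=a-\frac n\kappa+o(1).$$
In particular $\bar u\in[1.7,2.5]$. All estimates below are uniform over admissible pairs.

Let $\zeta_q$ be the distribution on $\{0,1,2,\dots\}$ with weights proportional to $q^u2^{-u(u+1)/2}$. Its mean, and its mean conditioned on $u\ge1$, increase with $q$. For $q=1$ the mean is less than $1/2$. For $q=8$ the weights are $1,4,8,8,4,1,2^{-3},2^{-7},2^{-12},\dots$, so the mean is $2.518\ldots$ and the conditional mean is $2.618\ldots$

**Lemma 4.1.** *For admissible $(N,k)$, the minimum in (2.3) is attained at a point where*
$$\sum_s m_s=k,\qquad\sum_s sm_s=N,\qquad m_a=\lambda\mu_a.\tag{4.1}$$
*At this point $\lambda=\Theta(1/\mu)$, $-\log x\sim c_0L^2$ and $x(y/n)^\alpha=\Theta(W)$. Further,*
$$\Phi(N,k)=\Big(\frac{\theta+\bar u}{c_0}-1+o(1)\Big)n.\tag{4.2}$$

**Proof.** The function in (2.3) is convex in $(\log x,\log y,\lambda)$, and it tends to infinity along every ray because $1<N/k<a$. So it has a minimum, and (4.1) says that the gradient vanishes there. In particular $0<\lambda\le k/\mu_a=o(1)$.

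Put $q:=a2^a/y$. Then
$$m_{a-u}\ \propto\ q^u2^{-u(u+1)/2}\,\frac{(a)_u}{a^u}\,e^{-\lambda\mathbf 1[u=0]},\qquad0\le u<a.\tag{4.3}$$
These weights have mean $\bar u\in[1.7,2.5]$. Comparing with $\zeta_1$ and $\zeta_8$, we find $1\le q\le8$.

Hence $y/n=\Theta(n/L)$ and $m_a,m_{a-1}=\Theta(k)$. It follows that $\lambda$ and $x(y/n)^a$ are both $\Theta(k/\mu_a)=\Theta(1/\mu)$. This gives the claims on $\lambda$, $x$ and $y$. Substituting in (2.3), we obtain
$$\Phi=-N+(ka-N)\log(y/n)+k\log\mu+o(n)=-n+kL(\bar u+\theta)+o(n).\qquad\square$$

In the sequel, $\lambda=\lambda(N,k)$ denotes this minimizing value. Note that
$$\lambda^2\mu_a=\Theta(W),\qquad\lambda^2\Delta_a=O(L^2).\tag{4.4}$$

For integer $k$, a *profile* is a sequence $\mathbf k=(k_1,\dots,k_a)$ of non-negative integers with $\sum k_s=k$ and $\sum sk_s=N$. The expected number of partitions of a given $N$-set into independent sets, of which $k_s$ have size $s$, is
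$$z(\mathbf k):=N!\Big/\prod_s d_s^{k_s}k_s!.$$
A class of size $a-u$ is said to have *deficiency* $u$. For a given profile, let $\psi(\ell)$ be the largest total deficiency of $\ell$ of its classes.

**Lemma 4.2.** *Let $(N,k)$ be admissible, with $k$ an integer.*

(i) $\sum_{\mathbf k}z(\mathbf k)\,e^{-\lambda k_a+\lambda^2\mu_a/2}\le e^{\Phi(N,k)}$.

(ii) *There is a profile whose term in this sum is $e^{\Phi(N,k)-O(L^2)}$, which has $k_a=\lambda\mu_a+O(L^2)$ and no deficiency above $2\sqrt L$, and for which*
$$\psi(\ell)\le\ell\big(C+\tfrac1{10}\log(k/\ell)\big),\tag{4.5}$$
$$\psi(\ell)\le\ell\big(\bar u+2.62\log(k/\ell)\big)+o(k)\tag{4.6}$$
*for $1\le\ell\le k$. Here $C$ is an absolute constant.*

**Proof.** From the definitions,
$$z(\mathbf k)\,e^{-\lambda k_a+\lambda^2\mu_a/2}=e^{\Phi(N,k)}\prod_s\mathbb P(\mathrm{Po}(m_s)=k_s),$$
which gives (i).

For (ii), let $k_s=\lfloor m_s\rfloor$ for $s\le a-2$, and determine $k_{a-1}$ and $k_a$ from the two constraints. By (4.1), they differ from $m_{a-1}$ and $m_a$ by $O(L^2)$. Each of the $a$ Poisson probabilities is then at least $1/n$.

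By (4.3), $m_{a-u}=O(k8^u2^{-u(u+1)/2})$, which is less than 1 for $u>2\sqrt L$. The same bound gives $\sum_uk_{a-u}e^{10u}=O(k)$, and (4.5) follows by Jensen's inequality.

Also by (4.3), $\sum_u(1+u)\,|k_{a-u}/k-\zeta_q(u)|=o(1)$. It is therefore enough to prove the analogue of (4.6) for a random variable $U\sim\zeta_q$ with $q\le8$. Let $Q$ be the non-increasing rearrangement of $U$ on $(0,1)$, and let $\Psi(\tau):=\tau^{-1}\int_0^\tau Q$. If $Q(\tau)=u$, then
$$-\tau\Psi'(\tau)=\Psi(\tau)-u\le\mathbb E(U-u\mid U>u)\le2.62,$$
because the law of $U-u$ given $U>u$ is $\zeta_{q2^{-u}}$ conditioned on being positive. Integrating, we obtain $\Psi(\tau)\le\mathbb EU+2.62\log(1/\tau)$, as required. □

**Lemma 4.3.** (i) *Uniformly in $\mathcal A$, all difference quotients of $F(\mathcal A,\cdot)$ on $I$ are $(1+o(1))c_0L^2$. There is a unique zero $K=K(\mathcal A)\in I$, and $a-n/K=c_0-\theta+o(1)$.*

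(ii) *With $f_n:=\mathbb EK(\mathcal H)$, we have $K(\mathcal H)=f_n-\gamma(|\mathcal H|-\mu)+o_p(\sigma)$.*

**Proof.** Given two admissible pairs, insert the minimizer for each into the expression (2.3) for the other. By Lemma 4.1, this shows that the difference quotients of $\Phi$ in $k$ are $(1+o(1))c_0L^2$, and that
$$\Phi(N-\alpha,k-1)-\Phi(N,k)=\log W+O(1).\tag{4.7}$$
Now $M_0=1$, and $\log M_b\le2\mu\alpha L=o(n)$ for $b\le 2\mu$. So (4.2) gives
$$F(\mathcal A,\kappa)=\big((\theta+a-n/\kappa)/c_0-1+o(1)\big)n.$$
Since $1.88<c_0-\theta<2.39$, part (i) follows.

For (ii), let $S\notin\mathcal A$. Then
$$M_b(\mathcal A)\le M_b(\mathcal A\cup\{S\})\le M_b(\mathcal A)+M_{b-1}(\mathcal A),$$
with equality on the right if $S$ meets no member of $\mathcal A$. By (4.7), adding $S$ increases $F$ by an amount between 0 and $\log W+O(1)$. The increase is $\log W+O(1)$ if $S$ meets no member of $\mathcal A$ and $|\mathcal A|\le2\mu-1$.

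Since $W\to\infty$, the change $D_SK$ in $K$ thus always satisfies $|D_SK|\le2\gamma$, and in the latter case $D_SK=-(1+o(1))\gamma$. For $\mathcal A=\mathcal H\setminus\{S\}$, this case has probability at least $1-\mu\alpha^2/n-o(1)=1-o(1)$. The Efron–Stein inequality now yields
$$\operatorname{Var}\big(K(\mathcal H)+\gamma|\mathcal H|\big)\le2^{-\binom\alpha2}\sum_S\mathbb E(D_SK+\gamma)^2=o(\gamma^2\mu).\qquad\square$$

## 5. The overlap of two partitions

In this section and the next we fix a good family $\mathcal A$ and an admissible pair $(N,k)$ with $N=n-\alpha b$. We assume that $k$ is an integer, $M_b=M_b(\mathcal A)\ge1$, and
$$\theta+\bar u=c_0+o(1).\tag{5.1}$$
We also fix the profile $\mathbf k$ from Lemma 4.2(ii). The family $\mathcal A$ is deterministic here and unrelated to the random graph.

Let $\mathcal V$ consist of the sets $V\setminus\bigcup\mathcal B$, where $\mathcal B\subseteq\mathcal A$ is a family of $b$ disjoint sets. Since $\mathcal A$ is good, distinct families give distinct sets, so $|\mathcal V|=M_b$. Moreover, for $U\in\mathcal V$ and $d\ge0$,
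$$\#\{U'\in\mathcal V:|U'\setminus U|\le d\}\le5^d.\tag{5.2}$$
Indeed, the family for $U'$ arises from the family for $U$ by replacing at most $2d/\alpha$ members. This can be done in at most $n^{4d/\alpha}\le5^d$ ways.

Let $\Omega$ be the set of all partitions, with profile $\mathbf k$, of members of $\mathcal V$. A partition is *proper* if its classes are independent. For $\pi,\pi'\in\Omega$, let $\operatorname{ov}=\operatorname{ov}(\pi,\pi')$ be the number of pairs that lie inside a class of $\pi$ and also inside a class of $\pi'$. Let $J$ be the number of common classes of size $a$.

A *cell* is the intersection of a class of $\pi$ with a class of $\pi'$. It is *major* if its size is at least $a-h$, and *minor* if its size is at least 2 and less than $a-h$. A class contains at most one major cell. We say that $\pi$ and $\pi'$ are *close* if there are more than $(1-\delta)k$ major cells, where $\delta$ is the constant in the next lemma.

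**Lemma 5.1.** *If $\delta\in(0,1/10]$ is a sufficiently small absolute constant, then for every $\pi\in\Omega$,*
$$\sum_{\pi'\text{ close to }\pi}\mathbb P_\pi(\pi'\text{ is proper})\le\exp\big(e^{L^{3/4}}\big).$$

**Proof.** Let $\pi$ and $\pi'$ partition $U$ and $U'$, respectively. Call a class *anchored* if it contains a major cell, and *loose* otherwise. Both partitions have the same number $\ell<\delta k$ of loose classes. Let $P$ be the union of $U'\setminus U$ and the loose classes of $\pi$. Let $Q$ be the union of the loose classes of $\pi'$.

A vertex of an anchored class of $\pi'$ that lies outside its major cell is called *incoming*. Let there be $H_1$ incoming vertices in $P$, and $H_2$ others. Let $p$ be the number of vertices of $Q$ that lie in anchored classes of $\pi$.

Since $|U'\setminus U|=|U\setminus U'|$, we have $|P\cap U'|\ge\ell a-\psi(\ell)$. Also $|P\cap U'|-H_1+p=|Q|\le\ell a$. Hence
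$$p\le H_1+\psi(\ell),\qquad|U'\setminus U|\le\ell a+H_1,\qquad|P|\le2\ell a+H_1.$$

Given $\ell,H_1,H_2$, we make the following choices.

- The loose classes of $\pi$, in at most $n^\ell$ ways.
- The set $U'$, in at most $5^{\ell a+H_1}$ ways by (5.2).
- The incoming vertices in $P$ and the classes they join, in at most $2^{2\ell a+H_1}k^{H_1}$ ways.
- The other incoming vertices and the classes they join, in at most $(nk)^{H_2}/H_2!$ ways.
- The vertices of $Q$ in anchored classes of $\pi$, in at most $\sum_{p\le H_1+\psi(\ell)}\binom np\le3\cdot2^{H_1}n^{H_1+\psi(\ell)}/H_1!$ ways.

These choices determine the anchored classes of $\pi'$, the set $Q$, and the sizes $s_1,\dots,s_\ell$ of the loose classes of $\pi'$.

Each incoming vertex must be non-adjacent to the major cell it joins. None of these pairs lies inside a class of $\pi$, so this has probability at most $2^{-(a-h)(H_1+H_2)}$. Since $nk2^{h-a}=O(2^hL)$, the sum over $H_1$, $H_2$ and the choices above is at most
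$$n^{O(\ell)+\psi(\ell)}\exp\big(O(2^hL)\big).\tag{5.3}$$

It remains to bound the expected number of proper partitions of $Q$ into classes of sizes $s_1,\dots,s_\ell$ with no major cell. This involves only pairs not considered so far. Put $n_0:=\max(\ell a,\,n2^{-h/4})$, so that $|Q|\le n_0\le n$.

Label the classes, and sum over all lists of minor cells $T$, each with the label $l$ of the class containing it. The number of labelled partitions compatible with a given list is at most
$$\prod_{i=1}^\ell\frac{n_0^{s_i}}{s_i!}\ \prod_{(T,l)}\frac{(s_l)_{|T|}}{n_0^{|T|}}.$$
A partition with exactly these minor cells is proper with probability $\prod_i2^{-\binom{s_i}2}\prod_T2^{\binom{|T|}2}$. For any class $C$ of $\pi$ and any $s\le a$,
$$\sum_{T\subseteq C,\ |T|=r}2^{\binom r2}(s)_r\,n^{-r}\le\beta_r.\tag{5.4}$$
By (3.2), (3.1) and $s_i\ge L$, the expectation is thus at most
$$\exp\Big(k^2\sum_{r=2}^{a-h}\beta_r(n/n_0)^r\Big)\prod_i\frac{n_0^{s_i}}{d_{s_i}}\le\exp\big(O(2^hL^2)\big)\,n^{3\ell+\psi(\ell)-\ell\log(n/n_0)}.$$

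Together with (5.3), this shows that the contribution of a given $\ell$ is at most
$$\exp\big(O(2^hL^2)\big)\,n^{C_1\ell+2\psi(\ell)-\ell\log(n/n_0)},$$
where $C_1$ is an absolute constant. We claim that the exponent of $n$ is at most $-\ell$.

If $n_0=\ell a$, then $\log(n/n_0)=\log(k/\ell)+o(1)$ and $k/\ell>1/\delta$, so the claim follows from (4.5) when $\delta$ is small. Otherwise $\log(n/n_0)=(h\log2)/4$, and it follows from $\psi(\ell)\le2\ell\sqrt L$. We now sum over $\ell\ge0$ and use $2^hL^2=o(e^{L^{3/4}})$. □

**Lemma 5.2.** *Let $\pi\in\Omega$, let $\pi'$ be uniformly random in $\Omega$, and put $t:=a^2WL$. Then*
$$\mathbb E\big(2^{\operatorname{ov}}e^{2\lambda J};\ \text{not close}\big)\le\exp\big(k_a^2/\mu_a+O(L^2)\big),\tag{5.5}$$
$$\mathbb E\big(2^{\operatorname{ov}}e^{2\lambda J};\ \text{not close},\ \operatorname{ov}>t\big)\le e^{-WL/2}.\tag{5.6}$$

**Proof.** Condition on the set partitioned by $\pi'$, and label the classes of $\pi'$, with sizes $s_1,\dots,s_k$. Let $i$ be the number of minor cells. For $0\le j\le(1-\delta)k$, define
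$$E_j:=\mathbb E\big(2^{\operatorname{ov}}e^{2\lambda J+i};\ \text{there are exactly }j\text{ major cells}\big).$$

We sum over all lists of major and minor cells $T$ with their labels $l$. Suppose that the major cells have total size $n_1\le ja$ and the minor cells have total size $n_2$. The probability that every $T$ lies in its prescribed class is at most
$$\prod_{(T,l)}(s_l)_{|T|}\Big/(N)_{n_1+n_2}.$$
Let $\varphi(\rho):=\rho+(1-\rho)\log(1-\rho)$. This function is increasing on $[0,1]$, and $\varphi(\rho)\le\rho^2$. Since $N-n_1\ge\delta N/2$ and $(w)_r\ge(w/e)^r$ for integers $w\ge r$,
$$(N)_{n_1+n_2}=(N)_{n_1}(N-n_1)_{n_2}\ge N^{n_1}e^{-N\varphi(ja/N)}(\delta n/6)^{n_2}.$$

By (5.4) and (3.2), the minor cells contribute a factor of at most
$$\exp\Big(ek^2\sum_{r=2}^{a-h}\beta_r(6/\delta)^r\Big)=e^{O(L^2)}.$$
The total weight of all choices of a single major cell is at most
$$\Gamma:=e^{2\lambda}k_a^2\frac{d_a}{N^a}+2k^2\sum_{r=a-h}^{a-1}\beta_r\le\frac{k_a^2}{\mu_a}+O(L^2)=O(W).$$
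Here we used Lemma 3.1, $\lambda W=o(1)$ and $W\mu L^2/n=L$. Consequently
$$E_j\le e^{O(L^2)}\,\frac{\Gamma^j}{j!}\,e^{j^2a^2/N}.\tag{5.7}$$
We consider three ranges of $j$.

*The range $j\le WL$.* Here $j^2a^2/N=O(L^2)$, because $W\le\sqrt n/L$. Hence
$$\sum_{j\le WL}E_j\le\exp\big(k_a^2/\mu_a+O(L^2)\big).\tag{5.8}$$

*The range $WL<j\le\delta k$.* The function $j\mapsto(e\Gamma/j)\,e^{ja^2/N}$ is log-convex. It is $O(1/L)$ at $j=WL$, and it is at most $n^{-1/2+\delta c_0+o(1)}=o(1)$ at $j=\delta k$. So (5.7) gives $E_j\le e^{O(L^2)-j}$.

*The range $\delta k<j\le(1-\delta)k$.* Here we first choose the set $\mathcal C$ of classes of $\pi$ that contain major cells, in at most $2^k$ ways. Consider a class in $\mathcal C$ with deficiency $u$. By (5.4), Lemma 3.1 and (3.1), the choices of its major cell and label have total weight at most
$$4k\beta_{a-u}=n^{-\theta-u+o(1+u)}.$$
The factor $e^{2\lambda J}$ is $e^{o(n)}$.

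Put $\tau:=1-j/k$. By (4.6), the total deficiency of $\mathcal C$ is at least
$$k\bar u-\psi(k-j)\ge k\big((1-\tau)\bar u-2.62\,\tau\log(1/\tau)-o(1)\big).$$
Using $kL\sim n/c_0$ and (5.1), we obtain
$$\begin{aligned}\frac1n\log E_j&\le\varphi(1-\tau)-(1-\tau)+\frac{2.62}{c_0}\,\tau\log\frac1\tau+o(1)\\&=-\Big(1-\frac{2.62}{c_0}\Big)\tau\log\frac1\tau+o(1).\end{aligned}$$
Since $c_0>2.62$ and $\delta\le\tau\le1-\delta$, we have $E_j\le e^{-cn}$ for a constant $c>0$.

The last two ranges together contribute at most $e^{-WL+O(L^2)}$, and (5.5) follows. If $\operatorname{ov}>t$, then $j>WL$ or $i>WL$. Because of the factor $e^i$ in $E_j$, the case $j\le WL<i$ contributes at most $e^{-WL}$ times (5.8). Since $W\ge L^3$, this proves (5.6). □

## 6. A weighted second moment

We shall use Talagrand's inequality [17, Theorem 4.1.1] in the following form. Let $\mathcal G$ and $\mathcal F$ be sets of graphs on $V$. Suppose that for every $G\in\mathcal G$ there are weights $\nu_e\ge0$ with $\sum_e\nu_e^2\le B^2$, such that $\sum_{e\in G\triangle G'}\nu_e\ge sB$ for all $G'\in\mathcal F$. Then
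$$\mathbb P(\mathcal G)\,\mathbb P(\mathcal F)\le e^{-s^2/4}.\tag{6.1}$$

**Proposition 6.1.** *In the setting of Section 5, suppose that*
$$\log M_b+\Phi(N,k)\ge L^3\sqrt W+e^{L^{3/4}}.\tag{6.2}$$
*Then, with probability at least $1-e^{-L^3}$, some $\pi\in\Omega$ has at most $L^4\sqrt W$ edges of $G(n,1/2)$ inside its classes.*

**Proof.** Let $Z$ be the number of proper $\pi\in\Omega$. Put
$$v:=L^2/\sqrt{\mu_a},\qquad x_0:=(1-v)\mu_a,\qquad Y:=Ze^{-\lambda X}\mathbf 1[X\ge x_0],$$
$$\omega:=\exp\big(-\lambda k_a-\lambda\mu_a+\lambda^2\mu_a/2\big).$$
Since $\mathbb EZ=M_bz(\mathbf k)$, Lemma 4.2 gives
$$\omega\,\mathbb EZ=M_b\exp\big(\Phi(N,k)-\lambda\mu_a+O(L^2)\big).\tag{6.3}$$

*The first moment.* Let $\pi\in\Omega$. By Lemma 3.3(iii), $\mathbb E_\pi e^{-\lambda X}\ge\omega e^{-O(L^2)}$. By Lemma 3.3(i) and (ii), (3.4) and (4.4),
$$\begin{aligned}\mathbb E_\pi\big(e^{-\lambda X};X<x_0\big)&\le e^{vx_0}\,\mathbb E_\pi e^{-(\lambda+v)X}\\&\le\omega\exp\big(-v^2\mu_a/2+v(\lambda\mu_a-k_a)+O(L^3)\big)\le\omega e^{-L^4/3}.\end{aligned}$$
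Hence
$$\mathbb EY\ge e^{-O(L^2)}\,\omega\,\mathbb EZ.\tag{6.4}$$

*The second moment.* We write $Y^2$ as a sum over pairs $(\pi,\pi')$. The probability that both partitions are proper is $2^{\operatorname{ov}}$ times the product of the two probabilities. Together they have $2k_a-J$ distinct classes of size $a$. So Lemma 3.3(i) and (ii) give
$$\mathbb E\big(e^{-2\lambda X}\mid\pi,\pi'\text{ proper}\big)\le\omega^2\exp\big(2\lambda J-2\lambda k_a+\lambda^2\mu_a+O(L^2)\big).$$
Here $-2\lambda k_a+\lambda^2\mu_a=-k_a^2/\mu_a+o(1)$, which cancels the main term in (5.5). Thus the pairs that are not close contribute at most $e^{O(L^2)}(\omega\mathbb EZ)^2$ to $\mathbb EY^2$. By (5.6), those among them with $\operatorname{ov}>t$ contribute at most $e^{-L^4/3}(\omega\mathbb EZ)^2$.

For close pairs we use $e^{-2\lambda X}\mathbf 1[X\ge x_0]\le e^{-\lambda x_0}e^{-\lambda X}$. By Lemmas 3.3 and 5.1, they contribute at most
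$$\exp\big(-\lambda x_0+e^{L^{3/4}}+O(L^2)\big)\,\omega\,\mathbb EZ.$$
Since $\lambda v\mu_a=O(L^2\sqrt W)$, it follows from (6.2) and (6.3) that this is at most $e^{-L^4}(\omega\mathbb EZ)^2$.

Let $Y'$ be the part of $Y^2$ that comes from pairs with $\operatorname{ov}>t$. With (6.4), we have shown that
$$\mathbb EY^2\le e^{O(L^2)}(\mathbb EY)^2,\qquad\mathbb EY'\le e^{-L^3}(\mathbb EY)^2.$$

*Amplification.* Let $\mathcal G$ be the event that $Y\ge\mathbb EY/2$ and $Y'\le Y^2/n^2$. By the Paley–Zygmund and Markov inequalities, $\mathbb P(\mathcal G)\ge e^{-O(L^2)}$.

For $G\in\mathcal G$, let $\nu_e$ be the proportion of proper $\pi\in\Omega$ in which the pair $e$ lies inside a class. Then $\sum_e\nu_e^2$ is the mean overlap of two independent, uniformly chosen proper partitions. Since $\operatorname{ov}\le n^2$,
$$\sum_e\nu_e^2\le t+1=O(WL^3).$$

Let $\mathcal F$ be the set of graphs for which the conclusion of the proposition fails, and let $G'\in\mathcal F$. Every partition in $\Omega$ that is proper for $G$ has more than $L^4\sqrt W$ edges of $G'$ inside its classes, and none of these is an edge of $G$. Averaging over these partitions,
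$$\sum_{e\in G\triangle G'}\nu_e\ge L^4\sqrt W\ge L^2\sqrt{t+1}.$$
By (6.1), $\mathbb P(\mathcal F)\le e^{O(L^2)-L^4/4}\le e^{-L^3}$. □

## 7. Proofs of the main results

**Proof of Theorem 2.2.** The event $\mathcal E:=\{X\le\mu_a+L\sqrt{\mu_a}\}$ holds whp. For every admissible pair, (4.4) and Lemma 3.3(i) give
$$\mathbf 1_{\mathcal E}\le e^{\lambda\mu_a+O(L\sqrt W)}e^{-\lambda X},\qquad\mathbb Ee^{-\lambda X}\le e^{-\lambda\mu_a+\lambda^2\mu_a/2+O(L^2)}.\tag{7.1}$$

*The lower bound.* Let $\kappa\in I$ and $0\le b\le2\mu$ be integers, and put $(N,k)=(n-\alpha b,\kappa-b)$. Let $Z_{b,\kappa}$ be the number of partitions of $V$ into $\kappa$ independent sets, of which $b$ have size $\alpha$ and the others are smaller. Such a partition consists of a family $\mathcal B$ of $\alpha$-sets and a partition $\pi$ of the remaining $N$ vertices.

Write $M_b=M_b(\mathcal A(G))$, and interpret $0/0$ as 0. Apply Lemma 3.3(ii), where $D$ is the set of pairs inside classes of $\pi$ and
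$$g=g_{\mathcal B}:=\mathbf 1[\mathcal B\subseteq\mathcal A(G)]/M_b.$$
This is allowed because $D$ contains no pair inside a member of $\mathcal B$, and deleting edges cannot decrease $M_b$. Sum over $\pi$ by Lemma 4.2(i), and then over $\mathcal B$, using $\sum_{\mathcal B}g_{\mathcal B}\le1$. We obtain
$$\mathbb E\big(e^{-\lambda X}Z_{b,\kappa}/M_b\big)\le2e^{\Phi(N,k)-\lambda^2\mu_a/2}\,\mathbb Ee^{-\lambda X}.$$
By (7.1), it follows that $\mathbb E(\mathbf 1_{\mathcal E}Z_{b,\kappa}/M_b)\le e^{\Phi(N,k)+O(L\sqrt W)}$.

There are at most $n^2$ pairs $(b,\kappa)$. By Markov's inequality, whp all integers $\kappa\in I$ therefore satisfy
$$\sum_{b\le2\mu}Z_{b,\kappa}\le\exp\big(F(\mathcal A(G),\kappa)+O(L\sqrt W)\big).$$
For $\kappa=\lfloor K(\mathcal A(G))-\sqrt W\rfloor$, the right-hand side is less than 1 by Lemma 4.3(i). Moreover, whp $X_{\alpha+1}=0$ and $X_\alpha\le2\mu$. Then $V$ has no partition into exactly $\kappa$ independent sets, and hence none into fewer. Thus whp $\chi(G)\ge K(\mathcal A(G))-\sqrt W$.

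*The upper bound.* Take $G,G_1,G_2$ from Lemma 3.4(ii). Condition on $G_2$, and assume that $\mathcal A:=\mathcal A(G_2)$ is good. Put
$$R:=\big\lceil L^4\sqrt W+e^{L^{3/4}}\big\rceil,\qquad\kappa:=\lceil K(\mathcal A)\rceil+R.$$
By Lemma 4.3(i), $F(\mathcal A,\kappa)\ge2L^2R$. Choose the $b$ that gives the largest term in the definition of $F(\mathcal A,\kappa)$, and put $(N,k)=(n-\alpha b,\kappa-b)$. Then (6.2) holds, and so does (5.1), by Lemma 4.3(i).

Apply Proposition 6.1 to $G_1$, and move one endpoint of each monochromatic edge to a new singleton class. After further splitting if necessary, we see that whp some member of $\mathcal V$ has a partition $\pi^*$ into exactly $k+R$ classes, each of size at most $a$ and independent in $G_1$.

Say that an $\alpha$-set *conflicts* with a partition if it meets one of its classes in at least two vertices. Put $s:=\lceil L^3R\rceil$. Let $Z^*$ count the choices of a partition $\pi^*$ as above, together with $s$ members of $\mathcal A(G_1)$ that conflict with $\pi^*$ and pairwise share at most one vertex.

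Under $\mathbb P_{\pi^*}$, the events that $s$ given sets of this kind are independent sets are mutually independent. By Lemma 3.2, the sum of the probabilities over all choices of the $s$ sets is thus at most $(O(L^2))^s/s!\le e^{-s}$.

Now use Lemma 3.3(ii) with $g=1$, where $D$ consists of the pairs inside classes of $\pi^*$ and inside the $s$ sets. Then use Lemma 4.2(i) and (7.1) for the pair $(N,k+R)$, with $\mathcal E$ referring to $G_1$. This gives
$$\mathbb E(\mathbf 1_{\mathcal E}Z^*)\le M_b(\mathcal A)\exp\big(\Phi(N,k+R)+O(L\sqrt W)-s\big)\le e^{O(L^2R)-s}=o(1),$$
because $F(\mathcal A,\kappa+R)=O(L^2R)$. Since $\mathcal A(G_1)$ is good whp, it follows that whp fewer than $s$ of its members conflict with $\pi^*$.

By Lemma 3.4(ii), whp $\mathcal A(G)=\mathcal A$ and every edge of $G$ that is not in $G_1$ lies inside a member of $\mathcal A(G_1)$. Colour $G$ using the classes of $\pi^*$ and the $b$ members of $\mathcal A$ that cover the remaining vertices. Then give each vertex of a conflicting member of $\mathcal A(G_1)$ a new colour. The resulting colouring is proper, so whp
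$$\chi(G)\le\kappa+R+\alpha s=K(\mathcal A(G))+O(L^4R).$$
This completes the proof, since $L^4R=o\big(L^8\sqrt{n/\mu}+\exp(L^{4/5})\big)$. □

**Proof of Theorem 2.1.** (i) Under (2.1), the error in Theorem 2.2 is $o(\sigma)$. Lemmas 3.4(i) and 4.3(ii) then give
$$\chi=f_n-\gamma(X_\alpha-\mu)+o_p(\sigma).$$
By Lemma 3.4(i), the law of $X_\alpha$ is within total variation distance $o(1)$ of a binomial law with mean $\mu\to\infty$ and success probability $o(1)$. This yields (2.2).

(ii) Let $e(G)$ be the number of edges of $G$. In the coupling of Lemma 3.4(ii), whp
$$X_\alpha(G)=X_\alpha(G_2),\qquad e(G)=e(G_1)+O(\mu L^2)=e(G_1)+o(n).$$
Since $G_1$ and $G_2$ are independent, $(\chi-f_n)/\sigma$ and the standardized number of edges converge jointly to two independent standard normal variables.

Adding an edge cannot decrease $\chi$, so $\chi$ is stochastically increasing with respect to $e(G)$. We can thus apply Nerman's theorem [14], in the form of [12, Corollary 2.4]. It states the following. Suppose that two standardized variables converge jointly to a normal vector $(\xi,\eta)$ with $\operatorname{Var}\eta>0$, and that the first is stochastically monotone with respect to the second. Then the first, conditioned on values of the second that tend to a real number $y$, converges in distribution to $(\xi\mid\eta=y)$.

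Here $\xi$ and $\eta$ are independent, so the limit is $N(0,1)$ for every $y$. The standardized value of $m$ is bounded, and (ii) follows by considering subsequences. □

**Proof of Corollary 2.3.** Under (2.4), we have $\sigma=n^{\theta/2+o(1)}$, and the error in Theorem 2.2 is at most $n^{\theta/2+o(1)}$. Lemmas 3.4(i) and 4.3(ii) give the first assertion. By Remark 2.4, there are infinitely many $n$ satisfying (2.4) with $\theta\to1/2$, which gives the second. The last assertion follows from (2.2). □

## References

[1] Achlioptas, D. and Peres, Y. (2004). The threshold for random $k$-SAT is $2^k\log2-O(k)$. *J. Amer. Math. Soc.* **17** 947–973.

[2] Anastos, M., Erde, J., Kang, M. and Pfenninger, V. (2025). The law of the circumference of sparse binomial random graphs. arXiv:2503.14336.

[3] Arratia, R., Goldstein, L. and Gordon, L. (1989). Two moments suffice for Poisson approximations: the Chen–Stein method. *Ann. Probab.* **17** 9–25.

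[4] Bollobás, B. (1988). The chromatic number of random graphs. *Combinatorica* **8** 49–55.

[5] Frieze, A. (1990). On the independence number of random graphs. *Discrete Math.* **81** 171–175.

[6] Glasgow, M., Kwan, M., Sah, A. and Sawhney, M. (2024). A central limit theorem for the matching number of a sparse random graph. arXiv:2402.05851.

[7] Heckel, A. (2018). The chromatic number of dense random graphs. *Random Structures Algorithms* **53** 140–182.

[8] Heckel, A. (2021). Non-concentration of the chromatic number of a random graph. *J. Amer. Math. Soc.* **34** 245–260.

[9] Heckel, A. and Panagiotou, K. (2023). Colouring random graphs: Tame colourings. arXiv:2306.07253.

[10] Heckel, A. and Riordan, O. (2023). How does the chromatic number of a random graph vary? *J. London Math. Soc.* **108** 1769–1815.

[11] Janson, S. (1994). The numbers of spanning trees, Hamilton cycles and perfect matchings in a random graph. *Combin. Probab. Comput.* **3** 97–126.

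[12] Janson, S. (2007). Monotonicity, asymptotic normality and vertex degrees in random graphs. *Bernoulli* **13** 952–965.

[13] Janson, S., Łuczak, T. and Ruciński, A. (2000). *Random Graphs*. New York: Wiley.

[14] Nerman, O. (1998). Stochastic monotonicity and conditioning in the limit. *Scand. J. Statist.* **25** 569–572.

[15] Scott, A. (2008). On the concentration of the chromatic number of random graphs. arXiv:0806.0178.

[16] Shamir, E. and Spencer, J. (1987). Sharp concentration of the chromatic number on random graphs $G_{n,p}$. *Combinatorica* **7** 121–129.

[17] Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. Inst. Hautes Études Sci.* **81** 73–205.

[18] Talagrand, M. (2003). *Spin Glasses: A Challenge for Mathematicians*. Berlin: Springer.
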